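# A proof of Davies' conjecture on the Hardy constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the best constant in Hardy's inequality with the distance to the boundary is at most $1/4$ for every bounded domain in $\mathbb R^n$, with no assumption on the boundary. The local Hardy constant is at most $1/4$ at every boundary point when $n=2,3$, as Davies conjectured in 1995. When $n\ge4$, the same holds except at points near which the complement has zero capacity, and this exception is necessary. We also prove $L^p$ versions, and determine the largest possible $L^p$ Hardy constant of an open subset of $\mathbb R^n$ for all $n\geq 2$ and $p>1$.

## 1. Introduction

Let $n\ge2$, let $\Omega\subsetneq\mathbb R^n$ be a nonempty open set, and put $d(x)=\operatorname{dist}(x,\mathbb R^n\setminus\Omega)$. For nonempty open $D\subset\Omega$ and $p\geq 1$, define
$$
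H_p(D;\Omega)=\inf_{0\ne\varphi\in C_c^\infty(D)}
\frac{\int|\nabla\varphi|^p}{\int|\varphi|^pd^{-p}} .
$$
The *Hardy constant* of $\Omega$ and the *local Hardy constant* at $y\in\partial\Omega$ are
$$
H_p(\Omega)=H_p(\Omega;\Omega),\qquad
h_p(y)=\lim_{R\downarrow0}H_p(\Omega\cap B(y,R);\Omega).
$$
The *weak Hardy constant* $H_w(\Omega)$ is the supremum of those $\alpha$ for which some $\beta$ satisfies
$$
\int|\nabla\varphi|^2\ge\alpha\int\varphi^2d^{-2}-\beta\int\varphi^2
\qquad\text{for all }\varphi\in C_c^\infty(\Omega).
$$
Since $d<R$ on $B(y,R)$, allowing such a lower-order term does not change $h_2(y)$. In particular,
$$
H_2(\Omega)\le H_w(\Omega)\le h_2(y). \tag{1}
$$

Davies [5] conjectured that $h_2(y)\le1/4$ at every boundary point of every bounded domain. This is Problem 2 in Barbatis' 2023 review [1], which notes that even the weaker statement $H_2(\Omega)\le1/4$ for all bounded domains was not known. For $n\ge4$ the local conjecture needs a qualification, because $h_2=(n-2)^2/4$ at the centre of a punctured ball.

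### Previous results

- Marcus, Mizel and Pinchover [13, Theorem 5] proved $H_p(\Omega)\le((p-1)/p)^p$ under a local regularity assumption. It holds, for example, when a piece of the boundary is $C^2$.
- For rough boundaries, a result of Davies and Mandouvalos [8] (see [6, §5]) gives $H_2(\Omega)\le(2+\alpha-n)^2/4$ when the boundary has interior Minkowski dimension $\alpha>n-2$. This bound exceeds $1/4$ as soon as $\alpha>n-1$.
- For arbitrary domains, Shafigullin [14] obtained bounds of the correct order as $n\to\infty$. That paper also discusses the known counterexamples for $n\geq4$.

### New results

We extend functions in $W_0^{1,p}$ by zero. Call $y\in\partial\Omega$ *$p$-removable* if
$$
W_0^{1,p}(\Omega\cap B)=W_0^{1,p}(B)
$$
for some ball $B$ centred at $y$, and hence for all smaller ones. Equivalently, $B\setminus\Omega$ has zero $p$-capacity [10, Theorem 2.43]. An $m$-removable point is $p$-removable for every $p\le m$. Put
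$$
p_n=2-\frac1{2(n-1)},
$$
so that $p_2=3/2$, $p_3=7/4$, and always $p_n<2$.

**Theorem 1.** Let $p\ge p_n$ and $y\in\partial\Omega$. If $h_p(y)>((p-1)/p)^p$, then $y$ is $\max\{p,2\}$-removable. Consequently, every bounded open set satisfies
$$
H_p(\Omega)\le\Big(\frac{p-1}{p}\Big)^p .
$$

**Theorem 2.** For every $p>1$, every $\Omega$ and every $y\in\partial\Omega$,
$$
H_p(\Omega)\le h_p(y)\le\Big(\frac{\max\{p-1,\;n-p\}}{p}\Big)^p .
$$
Equality holds for a half-space if $p\ge(n+1)/2$, and for $\mathbb R^n\setminus\{0\}$ if $p\le(n+1)/2$.

The case $p=2$ settles both forms of Davies' conjecture.

**Corollary 3.**

1. In every dimension, every bounded domain satisfies $H_2(\Omega)\le H_w(\Omega)\le1/4$.
2. If $n=2$ or $3$, then $h_2(y)\le1/4$ at every boundary point of every domain.
3. If $n\ge4$, then $h_2(y)\le1/4$ unless the complement has zero capacity near $y$. In all cases $h_2(y)\le(n-2)^2/4$.

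Some restriction on $p$ is necessary in Theorem 1.

**Proposition 4.** For each $n\ge2$ there is a bounded domain with $H_p(\Omega)>((p-1)/p)^p$ for all $p>1$ sufficiently close to $1$.

We do not determine the optimal lower limit on $p$ for bounded domains.

### Method

Zhao [16, §4], following D'Ambrosio and Dipierro [4], derives Hardy inequalities from a $p$-superharmonic function $u$ by applying the divergence theorem to $|\nabla u|^{p-2}\nabla u$ times a power weight. A similar identity appears in our argument, which bounds the Hardy constant from above. Here $u$ is a torsion function and the weight is a power of $d$.

A Hardy constant above the half-space value forces the energy of $u$ within distance $t$ of the boundary to be $O(t^\kappa)$ with $\kappa>1$. For $p=2$, this step follows Davies' boundary decay estimates [7], which are stated in [6] for Hardy constants at most $1/4$. See [9] for related estimates for the $p$-Laplacian.

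We then slide a small ball across the boundary. The torsional energy of its intersection with $\Omega$ is Hölder continuous in the centre with exponent $\kappa>1$, so it is constant. This forces the boundary to be removable. Corollary 3 uses only §§2–4 and §6.

## 2. Preliminaries

Write
$$
\Lambda_p(D)=p\,H_p(D;\Omega)^{1/p},\qquad \lambda_p(y)=p\,h_p(y)^{1/p}.
$$
The half-space value is then $p-1$. By Fatou's lemma, a Hardy inequality on $C_c^\infty(D)$ extends to $W_0^{1,p}(D)$. Recall that $|\nabla d|=1$ almost everywhere in $\Omega$.

The following monotonicity is due to Barbatis and Lamberti [2]. We include the proof because we need it locally.

**Lemma 5.** If $1\le p<s$, then $\Lambda_p(D)\le\Lambda_s(D)+s-p$. Hence $\lambda_p(y)\le\lambda_s(y)+s-p$.

*Proof.* Let $\psi\in C_c^\infty(D)$ satisfy $\|\psi/d\|_s=1$, and set $\varphi=|\psi|^{s/p}d^{1-s/p}$. Then $\|\varphi/d\|_p=1$ and
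$$
p|\nabla\varphi|\le s(|\psi|/d)^{s/p-1}|\nabla\psi|+(s-p)(|\psi|/d)^{s/p}.
$$
The Minkowski and Hölder inequalities give $p\|\nabla\varphi\|_p\le s\|\nabla\psi\|_s+s-p$. ∎

For $m>1$ and a bounded open set $D$, let
$$
J_m(v)=\int\Big(\frac{|\nabla v|^m}{m}-v\Big),\qquad
E_m(D)=\min_{v\in W_0^{1,m}(D)}J_m(v).
$$
The minimiser $u$ is unique and nonnegative. It is the *$m$-torsion function* of $D$, and satisfies
$$
\int|\nabla u|^{m-2}\nabla u\cdot\nabla\varphi=\int\varphi
\qquad(\varphi\in W_0^{1,m}(D)). \tag{2}
$$
If $D$ is empty, we take $u=0$ and $E_m(D)=0$.

Fix $y\in\partial\Omega$ and $R>0$. A *window* is a set
$$
D=\Omega\cap B(a,\rho)\qquad\text{with }B(a,\rho)\subset B(y,R).
$$
Throughout, $w=d+\varepsilon$ with $0<\varepsilon<1$. Constants $C$ are independent of the window and of $\varepsilon$.

Let $u$ be the $m$-torsion function of a window $D$, and let $1<\kappa\le m'=m/(m-1)$. Set
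$$
X=w^{-\kappa/m}\nabla u,\qquad
Y=\kappa u\,w^{-1-\kappa/m}\nabla d,\qquad
I_\varepsilon=\int_Du^mw^{-m-\kappa}<\infty .
$$
Then $\int|Y|^m=\kappa^mI_\varepsilon$. Testing (2) with $uw^{-\kappa}$ and applying Hölder's inequality gives
$$
\int|X|^{m-2}X\cdot(X-Y)=\int uw^{-\kappa}
\le I_\varepsilon^{1/m}\Big(\int_Dw^{m'-\kappa}\Big)^{1/m'}
\le CI_\varepsilon^{1/m}. \tag{3}
$$

## 3. The sliding lemma

**Lemma 6.** Let $m>1$ and $1<\kappa\le m'$. Suppose there is $M<\infty$ such that the $m$-torsion function $u$ of every window $D$ satisfies
$$
\int_Du^md^{-m-\kappa}\le M. \tag{4}
$$
Then $y$ is $m$-removable.

*Proof.* By (3) and Young's inequality,
$$
\int|X|^m\le\int|Y|^m+m\int uw^{-\kappa}\le C .
$$
Letting $\varepsilon\downarrow0$, we obtain, for every window,
$$
\int_D\big(|\nabla u|^m+u^md^{-m}+u\big)\,d^{-\kappa}\le C. \tag{5}
$$

Choose $a_0\in\Omega\cap B(y,R/2)$ and fix $0<\rho<d(a_0)$. Then $\rho<R/2$, so $D_a=\Omega\cap B(a,\rho)$ is a window for every $a\in B(y,R/2)$. Let $u_a$ be its torsion function, and put $e(a)=E_m(D_a)$.

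Take distinct $a,b\in B(y,R/2)$ and set
$$
t=|a-b|,\qquad \chi=\min\{1,(d/t-2)_+\},\qquad v=\chi u_a.
$$
Approximating $u_a$ by functions in $C_c^\infty(D_a)$ shows that $v$ is a $W^{1,m}$ limit of Lipschitz functions with compact support in $B(a,\rho)\cap\{d\ge2t\}$. Translation by $b-a$ maps this set into $D_b$. Therefore
$$
v(\cdot+a-b)\in W_0^{1,m}(D_b),\qquad\text{and so}\qquad e(b)\le J_m(v).
$$
We have $v=u_a$ on $\{d\ge3t\}$, and $|\nabla\chi|\le3/d$. Thus (5) yields
$$
e(b)-e(a)\le C\int_{D_a\cap\{d<3t\}}
\big(|\nabla u_a|^m+u_a^md^{-m}+u_a\big)\le Ct^\kappa .
$$
Exchanging $a$ and $b$ gives $|e(a)-e(b)|\le C|a-b|^\kappa$. Since $\kappa>1$, the function $e$ is constant on $B(y,R/2)$.

Put $B=B(y,\rho)$. Since $D_{a_0}$ is a full ball of radius $\rho$,
$$
E_m(\Omega\cap B)=e(y)=e(a_0)=E_m(B).
$$
By uniqueness of the minimiser, $u_y$ equals the torsion function of $B$, namely
$$
U(x)=c_{m,n}\big(\rho^{m'}-|x-y|^{m'}\big),\qquad c_{m,n}>0.
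$$
So $U\in W_0^{1,m}(\Omega\cap B)$. For any $\varphi\in C_c^\infty(B)$, the quotient $\varphi/U$ is Lipschitz. Hence $\varphi=(\varphi/U)U\in W_0^{1,m}(\Omega\cap B)$, and $y$ is $m$-removable. ∎

## 4. The case $p\ge2$

We need a sharp pointwise inequality. For $p=2$ it is an identity. The special case $Y=tX$ with $0\le t\le p$ is Burkholder's majorisation inequality [3].

**Lemma 7.** Let $p\ge2$ and $q=p-1$. For all $X,Y\in\mathbb R^n$,
$$
|pX-Y|^p\le q^p|Y|^p+p^2q^q\,|X|^{p-2}X\cdot(X-Y). \tag{6}
$$

*Proof.* Assume $p>2$. The case $X=0$ is clear, so by homogeneity take $|X|=1$. For fixed $|Y|$, the left side is a convex function of $X\cdot Y\in[-|Y|,|Y|]$, and the right side is affine. It therefore suffices to treat $Y=tX$, that is, to prove
$$
f(t):=q^p|t|^p-|p-t|^p+p^2q^q(1-t)\ge0\qquad(t\in\mathbb R).
$$

Put $\theta=q^{1/(q-1)}$. From $\log q\ge2(q-1)/(q+1)$ we get $\theta\ge e^{2/p}\ge1+2/p+2/p^2$. Hence
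$$
q\theta\ge p+1-\frac2{p^2},\qquad
\theta^{-1}\le1-\frac2{p+2}\le1-\frac2{p^2}.
$$
It follows that
$$
(p+\theta^{-1})^{q-1}\le(q\theta)^{q-1}=q^q. \tag{7}
$$
In particular, $f(0)=p^2(q^q-p^{q-1})\ge0$. Also $f(1)=f'(1)=0$, and
$$
f''(t)=pq\big(q^p|t|^{p-2}-|p-t|^{p-2}\big).
$$

*The range $t\ge1$.* Here $|p-t|\le qt$, so $f''\ge0$ and therefore $f\ge0$.

*The range $0\le t\le1$.* Here $f''$ is increasing and $f''(0)<0<f''(1)$. So $f$ is concave on some interval $[0,t_0]$ and convex on $[t_0,1]$. Convexity and $f(1)=f'(1)=0$ give $f\ge0$ on $[t_0,1]$. Concavity and $f(0),f(t_0)\ge0$ give $f\ge0$ on $[0,t_0]$.

*The range $t=-s\le0$.* Hölder's inequality, applied to $p+s=p^{1/q}p^{1-1/q}+(q^{1/q}s)q^{-1/q}$, and (7) give
$$
(p+s)^q\le(p+qs^q)(p+\theta^{-1})^{q-1}\le q^q(p+qs^q).
$$
Thus $f'(-s)=p\big[(p+s)^q-q^q(p+qs^q)\big]\le0$, and $f(-s)\ge f(0)\ge0$. ∎

**Proof of the local assertion of Theorem 1 for $p\ge2$.** Suppose $\lambda_p(y)>p-1$. Then there are $R>0$ and $\lambda>p-1$ such that
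$$
\lambda\|\varphi/d\|_p\le p\|\nabla\varphi\|_p
\qquad\text{for all }\varphi\in W_0^{1,p}(\Omega\cap B(y,R)). \tag{8}
$$
Choose $\kappa\in(1,p']$ with $\kappa(p-1)<\lambda$. Let $u$ be the $p$-torsion function of a window, and use the notation of §2 with $m=p$.

The function $\varphi=uw^{-\kappa/p}$ satisfies $p\nabla\varphi=pX-Y$. Since $w\ge d$, inequalities (8), (6) and (3) give
$$
\lambda^pI_\varepsilon\le\int|pX-Y|^p
\le\big(\kappa(p-1)\big)^pI_\varepsilon+CI_\varepsilon^{1/p}.
$$
Hence $I_\varepsilon\le C$. Letting $\varepsilon\downarrow0$ gives (4), and Lemma 6 shows that $y$ is $p$-removable. ∎

## 5. The case $p_n\le p<2$

Inequality (6) fails for $p<2$. We use the $2$-torsion function instead, together with the following theorem of Stein and Weiss [15]:

> If $F$ is the gradient of a harmonic function on an open subset of $\mathbb R^n$, then $|F|^\sigma$ is subharmonic for every positive $\sigma\ge(n-2)/(n-1)$.

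Suppose that $\lambda_p(y)>p-1$ and that $y$ is not $2$-removable. We derive a contradiction. By Lemma 5 the strict inequality survives a small increase of $p$, so we may assume $p_n<p<2$. Fix $R$ and $\lambda>p-1$ as in (8), and put
$$
r=2(p-1),\qquad \sigma=r-1\in\Big(\frac{n-2}{n-1},\,1\Big).
$$

### Step 0. Filling in removable points

Let $\Omega^*$ be the set of points having a neighbourhood $V$ with $C_c^\infty(V)\subset W_0^{1,2}(\Omega)$. This set is open and contains $\Omega$. Partitions of unity and cut-off functions show that
$$
W_0^{1,2}(\Omega^*)=W_0^{1,2}(\Omega),\qquad
W_0^{1,2}(\Omega^*\cap B)=W_0^{1,2}(\Omega\cap B)
$$
for every ball $B$. Consequently $(\Omega^*)^*=\Omega^*$, and $y$ is a boundary point of $\Omega^*$ that is not $2$-removable.

Since $p<2$, inequality (8) applies to every $\varphi\in C_c^\infty(\Omega^*\cap B(y,R))$. It remains true when $d$ is replaced by the larger distance function of $\Omega^*$. We may therefore assume $\Omega=\Omega^*$.

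Let $D=\Omega\cap B(a,\rho)$ be a nonempty window and $u$ its $2$-torsion function. Then $u$ is smooth and positive in $D$, with $-\Delta u=1$. The weak comparison principle gives
$$
u(x)\le\frac{\rho^2-|x-a|^2}{2n}\le R\,(\rho-|x-a|). \tag{9}
$$

### Step 1. Decay in $L^r$

We claim that for some $\kappa\in(1,2)$, independent of $D$,
$$
\int_Du^rd^{-r-\kappa}\le C. \tag{10}
$$
Write $\kappa=1+\eta$, where $0<\eta<\sigma$ will be chosen below. Define
$$
\nu=\nabla d,\qquad Z=\frac{w\nabla u}{u},\qquad
\mathrm d\mu=u^rw^{-r-\kappa}\,\mathrm dx,
$$
$$
I=\mu(D),\qquad S=\|2Z-\nu\|_{L^2(\mu)},\qquad T=\int_Du^\sigma w^{-\sigma-\eta}.
$$
By Hölder's inequality,
$$
T\le I^{\sigma/r}\Big(\int_Dw^{\sigma-\eta}\Big)^{1/r}\le CI^{\sigma/r}. \tag{11}
$$

Test (2) with $(u+\tau)^\sigma-\tau^\sigma$ and let $\tau\downarrow0$. Monotone convergence gives $\int_D u^{\sigma-1}|\nabla u|^2<\infty$, so $Z\in L^2(\mu)$.

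Next test with $\big((u+\tau)^\sigma-\tau^\sigma\big)w^{-\sigma-\eta}$. Dominated convergence gives
$$
\sigma\int Z\cdot(Z-\nu)\,\mathrm d\mu=\eta\int Z\cdot\nu\,\mathrm d\mu+T.
$$
Since $|2Z-\nu|^2=1+4Z\cdot(Z-\nu)$ and $4Z\cdot\nu\le|2Z-\nu|^2+3$, it follows that
$$
(\sigma-\eta)S^2\le(\sigma+3\eta)I+4T. \tag{12}
$$

Now let $\varphi=u^{r/p}w^{1-(r+\kappa)/p}$. Because $Z\in L^2(\mu)\subset L^p(\mu)$, we have $u^{r/p-1}\nabla u\in L^p(D)$. As $r<p$, dominated convergence shows that $(u+\tau)^{r/p}-\tau^{r/p}\to u^{r/p}$ in $W^{1,p}$. Hence $\varphi\in W_0^{1,p}(D)$. Moreover,
$$
(\varphi/w)^p\,\mathrm dx=\mathrm d\mu,\qquad
p\nabla\varphi=\frac{\varphi}{w}\big((p-1)(2Z-\nu)-\eta\nu\big).
$$
Applying (8), and then Hölder's inequality for $\mu$, we obtain
$$
\lambda\sqrt I\le(p-1)S+\eta\sqrt I. \tag{13}
$$
Combining (11), (12) and (13) gives
$$
\Big[(\sigma-\eta)\Big(\frac{\lambda-\eta}{p-1}\Big)^2-(\sigma+3\eta)\Big]I\le CI^{\sigma/r}.
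$$
Since $\lambda>p-1$, the bracket is positive for small $\eta$. Fix such an $\eta$. Then $I\le C$, and letting $\varepsilon\downarrow0$ proves (10).

### Step 2. A uniform gradient bound

For $x\in D$, let
$$
\delta(x)=\operatorname{dist}(x,\mathbb R^n\setminus D)=\min\{d(x),\,\rho-|x-a|\}.
$$
The function $z\mapsto u(z)+|z-x|^2/(2n)$ is positive and harmonic in $B(x,\delta(x))$. The standard gradient estimate at the centre gives
$$
|\nabla u|\le n\,u/\delta\qquad\text{in }D. \tag{14}
$$

The field $F=\nabla u+(x-a)/n$ is the gradient of a harmonic function. By the Stein–Weiss theorem,
$$
v=\big(|F|^\sigma-((n+1)R)^\sigma\big)_+
$$
is continuous and subharmonic in $D$.

We have $|F|\le nu/\delta+R$. So wherever $v>0$, we have $u/\delta>R$. At such points (9) forces $\delta=d$, and also $v\le C(u/d)^\sigma$. By (10),
$$
\int_Dv\,u\,\delta^{-2}\le C\int_Du^rd^{-r-1}<\infty. \tag{15}
$$

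Let $\chi_t\in C_c^\infty(D)$ be the indicator of $\{x\in D:\delta(x)>t/2\}$ mollified at scale $t/4$. Then $0\le\chi_t\le1$, $\chi_t=1$ near $\{\delta\ge t\}$, $|\nabla\chi_t|\le C/t$ and $|\Delta\chi_t|\le C/t^2$. Subharmonicity and (14) give
$$
0\le\int v\,\Delta(u\chi_t)
\le-\int v\chi_t+C\int_{D\cap\{\delta<t\}}v\,u\,\delta^{-2}.
$$
By (15), the last integral tends to zero as $t\downarrow0$. Hence $v=0$, and
$$
|\nabla u|\le L:=(n+2)R\qquad\text{in }D.
$$

### Step 3. Conclusion

The zero extension of $u$ has weak gradient bounded by $L$, so it has an $L$-Lipschitz representative on $\mathbb R^n$.

This representative vanishes on $\partial\Omega$. Indeed, if $u(z)>0$, then every smooth $\varphi$ supported sufficiently near $z$ satisfies $\varphi=(\varphi/u)u\in W_0^{1,2}(\Omega)$. Thus $z\in\Omega^*=\Omega$.

Therefore $u\le Ld$, and (10) gives
$$
\int_Du^2d^{-2-\kappa}\le L^{2-r}\int_Du^rd^{-r-\kappa}\le C
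$$
for every window. By Lemma 6, $y$ is $2$-removable. This contradiction completes the proof of the local assertion of Theorem 1. ∎

## 6. Bounded domains and the universal bound

**End of the proof of Theorem 1.** Let $\Omega$ be bounded, and let $y$ be a point of $\overline\Omega$ farthest from the origin. Then $y\in\partial\Omega$, and $B\setminus\Omega$ has positive measure for every ball $B$ centred at $y$. So $y$ is not removable for any exponent. Hence $H_p(\Omega)\le h_p(y)\le((p-1)/p)^p$. ∎

**Proof of Theorem 2.** We must show that $\lambda_p(y)\le\max\{p-1,n-p\}$.

First let $p\ge p_n$, and suppose $\lambda_p(y)>p-1$. By Theorem 1, $y$ is $p$-removable. Let $0<\lambda<\lambda_p(y)$. Since $d(x)\le|x-y|$, a sufficiently small ball $B$ centred at $y$ satisfies
$$
\lambda^p\int_B\frac{|\varphi|^p}{|x-y|^p}\le p^p\int_B|\nabla\varphi|^p
\qquad\text{for all }\varphi\in C_c^\infty(B).
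$$
Taking $\varphi=1$ near $y$ shows that $p<n$. By scaling, the inequality holds for all $\varphi\in C_c^\infty(\mathbb R^n)$. The sharp constant in this classical Hardy inequality is $((n-p)/p)^p$, so $\lambda\le n-p$. Hence $\lambda_p(y)\le n-p$.

Now let $1<p<p_n$. Since $p_n-1\le n-p_n$, the case just proved and Lemma 5 give
$$
\lambda_p(y)\le\lambda_{p_n}(y)+p_n-p\le n-p.
$$

The equality statements follow from the classical values $H_p(\mathbb R^n_+)=((p-1)/p)^p$ and $H_p(\mathbb R^n\setminus\{0\})=(|n-p|/p)^p$. ∎

**Proof of Corollary 3.** Part 1 follows from (1) and Theorem 1, applied at the farthest point used above. Parts 2 and 3 are Theorems 1 and 2 with $p=2$. ∎

## 7. Failure near $p=1$

We prove Proposition 4. It suffices to find a bounded domain with $\Lambda_1(\Omega)>0$, since Lemma 5 then gives
$$
\Lambda_p(\Omega)\ge\Lambda_1(\Omega)-(p-1)>p-1
\qquad\text{for }1<p<1+\tfrac12\Lambda_1(\Omega).
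$$
The required $L^1$ inequality follows from a standard chaining argument. Compare the weighted Hardy inequalities for snowflake domains of Koskela and Lehrbäck [11].

Let $G\subset\mathbb R^2$ be the von Koch snowflake domain, with distance function $d$. We use two classical facts.

- The boundary carries a measure $\omega$ with $\omega(B(z,t))\asymp t^\alpha$ for $z\in\partial G$ and $0<t\le\operatorname{diam}G$, where $\alpha=\log4/\log3>1$.
- As a quasidisc, $G$ is a uniform domain [12]. Thus any $x,x'\in G$ are joined by a curve of length at most $C|x-x'|$ along which $d(\xi)\ge c\min\{|\xi-x|,|\xi-x'|\}$.

Take a Whitney decomposition of $G$ into dyadic squares $Q$ of side $\ell_Q$, with slight enlargements $Q^*\subset G$ of bounded overlap. Let $f=|\varphi|$ with $\varphi\in C_c^\infty(G)$, and let $f_Q$ be its mean over $Q$. Let $z_Q$ be a boundary point nearest to $Q$.

For $z\in\partial G\cap B(z_Q,\ell_Q)$, a limit of uniform curves joins the centre of $Q$ to $z$. It has length at most $C\ell_Q$, and $d(\xi)\ge c|\xi-z|$ along it. The squares it meets contain a chain of distinct, successively touching squares from $Q$ to a square on which $f=0$. The Poincaré inequality along this chain gives
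$$
f_Q\le C\sum_{\substack{\ell_P\le C\ell_Q\\ \operatorname{dist}(z,P)\le C\ell_P}}
\ell_P^{-1}\int_{P^*}|\nabla f|.
$$
Write $P\prec Q$ if $\ell_P+\operatorname{dist}(P,Q)\le C'\ell_Q$, for a sufficiently large constant $C'$. Averaging over $z$ with respect to $\omega$ gives
$$
f_Q\le C\sum_{P\prec Q}\Big(\frac{\ell_P}{\ell_Q}\Big)^{\alpha}\ell_P^{-1}\int_{P^*}|\nabla f|.
$$
For fixed $P$, only boundedly many squares $Q$ of each dyadic size satisfy $P\prec Q$. Since $\alpha>1$,
$$
\int_G\frac fd\le C\sum_Q\ell_Qf_Q
\le C\sum_P\Big(\int_{P^*}|\nabla f|\Big)\sum_{Q:\,P\prec Q}\Big(\frac{\ell_P}{\ell_Q}\Big)^{\alpha-1}
\le C\int_G|\nabla f|.
$$
This proves the case $n=2$.

For $n\ge3$, place $G$ in the strip $(1,2)\times\mathbb R$ and set
$$
\Omega=\{(x',x_n)\in\mathbb R^{n-1}\times\mathbb R:(|x'|,x_n)\in G\}.
$$
This is a bounded domain, and its distance function is that of $G$ evaluated at $(|x'|,x_n)$. Apply the planar inequality in each meridian half-plane and integrate over $S^{n-2}$. Since $1\le|x'|^{n-2}\le2^{n-2}$ on $\Omega$, we obtain $\Lambda_1(\Omega)>0$. ∎

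## References

1. G. Barbatis, *The Hardy constant: a review*, arXiv:2311.08017.
2. G. Barbatis and P. D. Lamberti, *Monotonicity, continuity and differentiability results for the $L^p$ Hardy constant*, arXiv:1509.09107.
3. D. L. Burkholder, *A proof of Pełczyński's conjecture for the Haar system*, Studia Math. 91 (1988), 79–83.
4. L. D'Ambrosio and S. Dipierro, *Hardy inequalities on Riemannian manifolds and applications*, Ann. Inst. H. Poincaré Anal. Non Linéaire 31 (2014), 449–475.
5. E. B. Davies, *The Hardy constant*, Quart. J. Math. Oxford (2) 46 (1995), 417–431.
6. E. B. Davies, *A review of Hardy inequalities*, arXiv:math/9809159.
7. E. B. Davies, *Sharp boundary estimates for elliptic operators*, Math. Proc. Cambridge Philos. Soc. 129 (2000), 165–178.
8. E. B. Davies and N. Mandouvalos, *The hyperbolic geometry and spectrum of irregular domains*, Nonlinearity 3 (1990), 913–945.
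9. J. Fleckinger, E. M. Harrell and F. de Thélin, *Boundary behavior and estimates for solutions of equations containing the $p$-Laplacian*, Electron. J. Differential Equations (1999), No. 38.
10. J. Heinonen, T. Kilpeläinen and O. Martio, *Nonlinear Potential Theory of Degenerate Elliptic Equations*, Oxford University Press, 1993.
11. P. Koskela and J. Lehrbäck, *Weighted pointwise Hardy inequalities*, J. London Math. Soc. (2) 79 (2009), 757–779.
12. O. Martio and J. Sarvas, *Injectivity theorems in plane and space*, Ann. Acad. Sci. Fenn. Ser. A I Math. 4 (1979), 383–401.
13. M. Marcus, V. J. Mizel and Y. Pinchover, *On the best constant for Hardy's inequality in $\mathbb R^n$*, Trans. Amer. Math. Soc. 350 (1998), 3237–3255.
14. I. K. Shafigullin, *Lower bound for the Hardy constant for an arbitrary domain in $\mathbb R^n$*, Ufa Math. J. 9 (2017), no. 2, 102–108.
15. E. M. Stein and G. Weiss, *On the theory of harmonic functions of several variables, I*, Acta Math. 103 (1960), 25–62.
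16. W. Zhao, *Hardy inequalities with best constants on Finsler metric measure manifolds*, arXiv preprint, June 2019.
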